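\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\htau}{\hat\tau}
\newcommand{\hT}{\hat T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Fractional and parabolic Harnack inequalities]{A characterization of Harnack's inequality for fractional powers of diffusion operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a symmetric diffusion operator on a geodesic space with a doubling measure, and let $0<\sigma<1$. We prove that $L^\sigma$ satisfies the scale invariant \emph{elliptic} Harnack inequality if and only if $L$ satisfies a \emph{parabolic} Harnack inequality. No estimate on heat kernels, jump kernels or exit times is assumed. If the Harnack constant is uniform over Dirichlet domains, then doubling is also a consequence. Thus the inequality for one power implies it for all powers, and it is stable under bounded changes of the coefficients. Examples show that $L^\sigma$ does not inherit the elliptic Harnack inequality from $L$, and that without doubling $L$ does not inherit it from $L^\sigma$.
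\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fractional powers $L^\sigma$ of second order operators are basic examples of nonlocal elliptic operators, and their regularity theory starts from Harnack's inequality. L. Caffarelli and L. Silvestre \cite{CS} derived this inequality for the fractional Laplacian from an extension problem. P. R. Stinga and J. L. Torrea \cite{ST} and P. R. Stinga and C. Zhang \cite{SZ} carried the method over to divergence form operators and to the operators of classical orthogonal expansions. The inequality is now known whenever the heat kernel of $L$ has two-sided Gaussian or sub-Gaussian bounds \cite{BLS1,BLS2,CKSV,LM}. All these results give sufficient conditions. They do not say which property of $L$ is responsible, or even whether $L^\sigma$ simply inherits Harnack's inequality from $L$.

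We give a necessary and sufficient condition. It applies to symmetric diffusion operators $L$ on an unbounded geodesic metric measure space $(M,d,\mu)$, among them:
\begin{itemize}
\item Laplacians on complete noncompact weighted Riemannian manifolds;
\item operators $-w^{-1}\operatorname{div}(a\nabla)$ on $L^2(\R^n,w\,dx)$, with $a$ symmetric and with $a^{\pm1}$, $w^{\pm1}$ measurable and only locally bounded;
\item operators degenerating like an $A_2$ weight, and H\"ormander sums of squares;
\item Laplacians on the unbounded Sierpi\'nski gasket and carpet.
\end{itemize}
The precise assumption is purely qualitative and is stated in Section \ref{sec:setting}.

For an open set $\Omega\subseteq M$ let $L_\Omega$ be $L$ with Dirichlet condition outside $\Omega$, and let $L_\Omega^\sigma=(L_\Omega)^\sigma$, $0<\sigma\le1$. We say that $L^\sigma_\Omega$ satisfies \emph{Harnack's inequality} with constant $C_H$ if
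\begin{equation}\label{H}
\sup_Bf\le C_H\inf_Bf
\end{equation}
whenever $B$ is a ball with $2B\subset\Omega$, $f\ge0$ in $\Omega$, and $L^\sigma_\Omega f=0$ in $2B$. A \emph{scale function} is a positive function $\Psi(x,r)$ such that, for some $C,\beta_1,\beta_2>0$,
$$C^{-1}\Big(\frac Rr\Big)^{\beta_1}\le\frac{\Psi(x,R)}{\Psi(y,r)}\le C\Big(\frac Rr\Big)^{\beta_2},\qquad 0<r\le R,\quad d(x,y)\le R.$$
The classical example is $r^2$. We say that $L$ satisfies the \emph{parabolic Harnack inequality} with scale $\Psi$ if there are $0<c_1<c_2<c_3<c_4$, $0<\delta<1$ and $C$ with the following property. For every ball $B=B(x,r)$, writing $\Psi=\Psi(x,r)$, every bounded weak solution $v\ge0$ of $v_t+Lv=0$ in $(0,c_4\Psi)\times B$ satisfies
\begin{equation}\label{PHI}
\operatorname*{ess\,sup}_{(c_1\Psi,c_2\Psi)\times\delta B}v\le C\operatorname*{ess\,inf}_{(c_3\Psi,c_4\Psi)\times\delta B}v.
\end{equation}
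Finally, $\E_x\tau_B=L_B^{-1}1(x)$ is the mean exit time from $B$ of the diffusion generated by $L$, and $\mu$ is \emph{doubling} if $\mu(2B)\le C\mu(B)$ for all balls.

\medskip
\noindent\textbf{Theorem A} (Characterization of the fractional Harnack inequality)\textbf{.} {\itshape The following are equivalent.
\begin{enumerate}[\upshape(a)]
\item For some $\sigma\in(0,1)$, the operators $L_\Omega^\sigma$ satisfy Harnack's inequality with a constant independent of the open set $\Omega\subseteq M$.
\item The measure $\mu$ is doubling and, for some $\sigma\in(0,1)$, $L^\sigma$ satisfies Harnack's inequality.
\item The measure $\mu$ is doubling, $L$ satisfies Harnack's inequality, and $\E_x\tau_{B(x,r)}$ is a scale function.
\item $L$ satisfies the parabolic Harnack inequality with some scale function.
\item The operators $L^\sigma_\Omega$ satisfy Harnack's inequality with a constant independent of $\Omega\subseteq M$ and of $\sigma\in(0,1]$.
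\end{enumerate}}

\medskip
In (b) one can neither allow $\sigma=1$ nor omit doubling.

\medskip
\noindent\textbf{Theorem B} (Sharpness)\textbf{.} {\itshape
\begin{enumerate}[\upshape(i)]
\item The operator $L=-(1+|x|^2)\Delta$ on $\R^3$ is symmetric for a doubling measure and satisfies Harnack's inequality, but no power $L^\sigma$, $0<\sigma<1$, does.
\item For each $\sigma\in(1/2,1)$ there are a diffusion operator $L$ and a geodesic distance on $\R$ such that $L^\sigma$ satisfies Harnack's inequality and $L$ does not.
\end{enumerate}}

\medskip
The new content of Theorem A is the necessity part, (a)$\Rightarrow$(b)$\Rightarrow$(c). The implication (c)$\Rightarrow$(d) follows from \cite{GT,BGK} by a change of metric used in \cite{BM}; see \cite{Telcs} for graphs. Versions of (d)$\Rightarrow$(e) are contained in the works quoted above, and we include a short proof.

The closest earlier converse we know is due to W. Hebisch and L. Saloff-Coste \cite{HSC}: on a manifold, \eqref{PHI} with $\Psi=r^2$ is equivalent to the elliptic Harnack inequality on $M\times\R$. Harnack's inequality for $L^{1/2}$ is a much weaker hypothesis. It concerns only traces on $M\times\{0\}$ of globally positive functions, and it holds on fractal-like manifolds, where the inequality on $M\times\R$ fails. The relations between elliptic and parabolic inequalities for jump processes in \cite{CKW1,CKW2} involve bounds on exit times or jump kernels in terms of a given scale function. Here these bounds and the scale function have to be produced from \eqref{H}. M. T. Barlow and M. Murugan \cite{BM}, see also \cite{KM}, showed that the elliptic inequality for $L$ amounts to a parabolic one \emph{after a change of the measure}. By Theorem A, the fractional powers detect whether that change is needed.

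Let us describe the method. In place of the Caffarelli--Silvestre extension we use
\begin{equation}\label{Q}
Q_tf=\frac{\sin\pi\sigma}{\pi}\int_0^\infty e^{-sL_\Omega}f\,\frac{t^\sigma\,ds}{s^\sigma(t+s)},\qquad t>0.
\end{equation}
By the spectral theorem $(\partial_t-L_\Omega)Q_tf=-t^{\sigma-1}L_\Omega^\sigma f/\Gamma(\sigma)$, so $Q_tf$ solves the backward heat equation wherever $L^\sigma_\Omega f=0$. This explains the sufficiency of (d).

There are two obstacles to the converse. First, a jump process may satisfy \eqref{H} although it typically stays close to its starting point and then jumps very far. Theorem \ref{thm:hit} excludes this for $L^\sigma$. We show that the underlying diffusion would have to accelerate exponentially along its paths, and that this makes the phenomenon worse at the next smaller scale, until it contradicts the right continuity of paths. Second, \eqref{H} does not see time changes of the jump process, so by itself it cannot exclude traps. We exclude them by a lower bound on the rate of long jumps (Lemma \ref{lem:trap}).

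As applications we obtain the stability of the fractional Harnack inequality, a criterion for Gaussian heat kernel bounds in terms of the kernel of one fractional power, and the classification of the regular covers of compact manifolds on which $(-\Delta)^\sigma$ satisfies Harnack's inequality.

Section \ref{sec:setting} contains the definitions, and Section \ref{sec:suff} the proof of (d)$\Rightarrow$(e). The hitting estimate is in Section \ref{sec:hit}. We prove (a)$\Rightarrow$(b) in Section \ref{sec:doubling} and (b)$\Rightarrow$(c)$\Rightarrow$(d) in Section \ref{sec:nec}. The implication (e)$\Rightarrow$(a) is trivial. Theorem B and the applications are in Section \ref{sec:ex}.

Balls are open, $KB$ is the concentric ball with $K$ times the radius, and $\asymp$ means comparability up to constants.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fractional operators and a mean value formula}\label{sec:setting}
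%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent\textbf{General assumption.} \textit{$(M,d)$ is an unbounded geodesic space whose closed balls are compact, and $\mu$ is a Radon measure with full support and no atoms. The operator $L\ge0$ is associated with a strongly local regular Dirichlet form $\cE$ on $L^2(M,\mu)$, see \cite{FOT}. Its diffusion $X$ can be started at every point. For every open $\Omega$, the diffusion $X^\Omega$ killed on leaving $\Omega$ has a transition density $p^\Omega_t(x,y)$ that is continuous on $(0,\infty)\times\Omega\times\Omega$, and $p^M_t>0$.}

\medskip
For the operators listed in the Introduction this follows from local parabolic regularity. None of our constants depends on a modulus of continuity.

Let $S$ be the $\sigma$-stable subordinator, $\E e^{-\lambda S_t}=e^{-t\lambda^\sigma}$, independent of $X$. The process generated by $L_\Omega^\sigma$ is $Y_t=X^\Omega_{S_t}$. Functions vanish at the cemetery point. We write $\tau_U$ and $\htau_U$ for the exit times of $X$ and $Y$ from an open set $U$, and
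$$T(U)=\sup_{x\in U}\E_x\tau_U,\qquad\hT(U)=\sup_{x\in U}\E_x\htau_U.$$
Both are finite for bounded $U$, because $p^M_t$ is positive and continuous. The function $\P_x(\tau_U>t)$ is lower semicontinuous in $x$, so by Dini's theorem
\begin{equation}\label{dini}
\P_x(\tau_U\le t)\to0\quad\hbox{as }t\to0,\hbox{ locally uniformly in }x\in U.
\end{equation}

\begin{defn}
A Borel function $f:\Omega\to[0,\infty]$ is a \emph{solution} of $L^\sigma_\Omega f=0$ in an open set $\cO\subset\Omega$ if $f(x)=\E_xf(Y_{\htau_U})$ for every open $U\Subset\cO$ and every $x\in U$.
\end{defn}

For bounded $f$ this agrees, up to null sets, with the notion of weak solution \cite{Chen}. For every Borel $\varphi\ge0$, the function $\E_x\varphi(Y_{\htau_U})$ is a solution in $U$. By truncating $\varphi$ we see that \eqref{H} for bounded solutions implies \eqref{H} for all solutions.

Let now $\sigma<1$ and $\ell(t)=\inf\{u:S_u>t\}$. We use the following classical facts, see \cite{Bertoin}.
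\begin{itemize}
\item $S_{t^\sigma}$ has the law of $tS_1$, and the density of $S_1$ is at most $C(1+s)^{-1-\sigma}$.
\item The potential measure of $S$ is $s^{\sigma-1}ds/\Gamma(\sigma)$. A given $t>0$ is almost surely outside the closure of the range of $S$.
\item The overshoot $S_{\ell(t)}-t$ has density $\pi^{-1}\sin(\pi\sigma)\,t^\sigma s^{-\sigma}(t+s)^{-1}$.
\end{itemize}
Hence, for $f\ge0$ and $Q_t$ as in \eqref{Q}, with a constant $C_\sigma\ge1$,
\begin{equation}\label{Qprop}
t\mapsto tQ_tf(x)\ \hbox{is nondecreasing},\qquad\E_xf(Y_{t^\sigma})\le C_\sigma Q_tf(x).
\end{equation}

\begin{lem}[Mean value formula]\label{lem:mvf}
Let $x\in U\Subset\Omega$ and $\tau=\tau_U$. The process $Y$ stays in $\overline U$ before time $\ell(\tau)$, and for every Borel $f\ge0$,
$$\E_x\big[f(Y_{\ell(\tau)})\,\big|\,\tau,X_\tau\big]=Q_\tau f(X_\tau).$$
If $f$ is a solution in a neighborhood of $\overline U$, then $f(x)=\E_xQ_\tau f(X_\tau)$.
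\end{lem}

\begin{proof}
For $u<\ell(\tau)$ we have $S_u\le\tau$, so $Y_u\in\overline U$. The ratio $(S_{\ell(\tau)}-\tau)/\tau$ is independent of $X$ and has the overshoot law for $t=1$. The first formula then follows from the strong Markov property of $X$ at $\tau$. Given $X$, the time $\ell(\tau)$ is a stopping time of $S$, and given $S$, the time $S_{\ell(\tau)}$ is a stopping time of $X$. So $Y$ starts afresh at $\ell(\tau)$. Since $\ell(\tau)\le\htau_{U'}$ whenever $U\Subset U'$, a solution satisfies $f(x)=\E_xf(Y_{\ell(\tau)})$.
\end{proof}

We will also use a standard iteration lemma \cite[Lemma~6.1]{Giusti}. If $\varphi\ge0$ is bounded on $[r,2r]$, then
\begin{equation}\label{iter}
\varphi(s)\le\tfrac12\varphi(s')+A\Big(\frac r{s'-s}\Big)^p\ \hbox{for all }r\le s<s'\le2r\quad\Longrightarrow\quad\varphi(r)\le C_pA.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
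\section{Harnack's inequality for fractional powers}\label{sec:suff}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of {\upshape(d)}$\Rightarrow${\upshape(e)}]
Fix $B=B(x,r)$ and $\Psi=\Psi(x,r)$. For a bounded Borel function $\Phi\ge0$ on $\R\times M$ put
$$v(t,y)=\E_y\Phi(t+\tau_{2B},X_{\tau_{2B}}).$$
The Markov property, the continuity of $p^{2B}_t$ and \eqref{dini} show that $v$ is continuous on $\R\times2B$. If $\Phi$ is mollified in $t$, then $v(t,\cdot)-L_{2B}^{-1}v_t(t,\cdot)=\E_\cdot\Phi(t,X_{\tau_{2B}})$ is $L$-harmonic in $2B$, so $v(-t,y)$ solves the heat equation there. We apply \eqref{PHI} and remove the mollification. With $I=((c_3-c_2)\Psi,(c_4-c_1)\Psi)$, this gives
\begin{equation}\label{back}
v(t+s,y)\le Cv(t,z),\qquad t\in\R,\ s\in I,\ y,z\in\delta B.
\end{equation}

Take first $\Phi=1_{(0,h]}(t)$. Then $v(0,x)=\P_x(\tau_{2B}\le h)$ and $\int_\R v(t,x)\,dt=h$. Averaging $v(0,x)\le Cv(-s,x)$ over $s\in I$ yields $\P_x(\tau_{2B}\le h)\le Ch/\Psi$. This holds for all balls. To leave $B(x,r)$ the diffusion has to leave two balls of radius $r/2$ in succession, each time starting from the center. Hence $\P_x(\tau_B\le h)\le C(h/\Psi)^2$, and
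\begin{equation}\label{negmom}
\E_x\big[1/\tau_{B(x,r)}\big]\le C/\Psi(x,r)\quad\hbox{for all }x,r.
\end{equation}

Now let $f\ge0$ solve $L^\sigma_\Omega f=0$ in $3B\subset\Omega$. Take $\Phi(t,y)=\min\{Q_tf(y),n\}$ for $t>0$, $y\in\Omega$, and $\Phi=0$ otherwise. For $\sigma=1$ read $Q_tf=f$. By \eqref{Qprop}, $t\Phi(t,y)$ is nondecreasing in $t>0$, and hence so is $tv(t,y)$. Fix $s\in I$ and let $\tau=\min\{\tau_{B(x,\delta r/2)},s\}$. By \eqref{back} and \eqref{negmom}, for $z\in\delta B$,
$$v(0,x)=\E_xv(\tau,X_\tau)\le\E_x\Big[\frac s\tau\,v(s,X_\tau)\Big]\le Cv(0,z).$$
Letting $n\to\infty$ and using Lemma \ref{lem:mvf} we get $f(x)\le Cf(z)$, with $C$ independent of $\sigma$ and $\Omega$. A chain of boundedly many such balls along geodesics gives \eqref{H}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Green functions and hitting probabilities}\label{sec:hit}
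%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we fix $\sigma\in(0,1)$ and $\Omega$, and assume only that $L^\sigma_\Omega$ satisfies \eqref{H}. Constants depend only on $\sigma$ and $C_H$.

Let $D\subset\Omega$ be bounded and open, and let $G_Df(x)=\E_x\int_0^{\htau_D}f(Y_t)\,dt$. Since $Y$ is symmetric and has transition densities, $G_D$ has a symmetric kernel $G_D(x,y)$ with respect to $\mu$, and $G_D(\cdot,y)$ is a solution in $D\setminus\{y\}$, see \cite[Chapter~VI, Section~1]{BG}. For open $A\subset D$ let
$$h_{A,D}(x)=\P_x(Y_t\in A\hbox{ for some }t<\htau_D).$$
This is a solution in $D\setminus\overline A$. For $B=B(x_0,r)$ with $5B\subset\Omega$ put
$$\kappa(B)=\inf\{h_{B,5B}(z):d(z,x_0)=3r\}.$$
The next lemma uses the symmetry of the Green function as M. T. Barlow \cite{Barlow} did for random walks.

\begin{lem}\label{lem:green}
Let $B=B(x_0,r)$, $5B\subset\Omega$, $d(z,x_0)=3r$, $G=G_{5B}$ and $g=g(B)=G(x_0,z)$. There is $p\ge1$ such that, for distinct $x,y\in B$,
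\begin{equation}\label{green}
G(z,y)\asymp g,\qquad C^{-1}\Big(\frac{d(x,y)}r\Big)^pg\le G(x,y)\le C\Big(\frac r{d(x,y)}\Big)^pg.
\end{equation}
If $A\subset B$ is open, $x\in B$ and $d(x,A)\ge\rho>0$, then
\begin{equation}\label{hA}
h_{A,5B}(x)\le C(r/\rho)^p\kappa(B).
\end{equation}
\end{lem}

\begin{proof}
The first estimate is \eqref{H} for $G(\cdot,z)$. For the second we may assume by symmetry that $d(y,z)\le d(x,z)$. Let $y_s$ be a unit speed geodesic from $y$ to $z$. It has length less than $4r$ and stays in $4\overline B$. Moreover $d(x,y_s)\ge d(x,z)-d(y_s,z)\ge s$ and $d(x,y_s)\ge d(x,y)-s$. So the ball with center $y_s$ and radius $\frac14\max\{s,d(x,y)\}$ lies in $5B\setminus\{x\}$. At most $C+C\log(2r/d(x,y))$ applications of \eqref{H} therefore compare $G(x,y)$ with $G(x,z)\asymp g$.

Next let $w_n(x)=1-\E_x\exp\big(-n\int_0^{\htau_{5B}}1_A(Y_t)\,dt\big)$. By the Markov property $w_n=G\big(n1_A(1-w_n)\big)$, so \eqref{green} gives $w_n(x)\le C(r/\rho)^pw_n(z)$. By right continuity $w_n$ increases to $h_{A,5B}\le h_{B,5B}$. Since $z$ is arbitrary, \eqref{hA} follows.
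\end{proof}

\begin{thm}[Hitting estimate]\label{thm:hit}
There is $\kappa_0=\kappa_0(\sigma,C_H)>0$ such that $h_{B,5B}\ge\kappa_0$ on $3\overline B$, for every ball $B$ with $5B\subset\Omega$.
\end{thm}

\begin{proof}
By passing to smaller concentric balls, it is enough to show that $\kappa(B)\ge\kappa_0$. Steps 1 to 4 prove that, if $\kappa_0$ is small enough and $0<\kappa\le\kappa_0$, then
\begin{equation}\label{claim}
\kappa(B)\le\kappa\quad\Longrightarrow\quad\kappa(\tfrac1{20}B)\le\kappa/2.
\end{equation}
Let $B=B(x_0,r)$, $\kappa(B)\le\kappa$, $k=\lceil\kappa^{-1/(2p)}\rceil\ge2$ and $\rho=r/(40k)$. By \eqref{hA},
\begin{equation}\label{eta}
h_{B\setminus\overline B(x,\rho/2),\,5B}(x)\le\eta:=C\kappa^{1/2},\qquad x\in B.
\end{equation}
Fix $s_0\ge1$ with $\P(S_1\le s_0)\ge1/2$, and put $\lambda=1/(2s_0)$ and $\varepsilon=1/(16C_\sigma C_H)$. We take $\kappa_0$ so small that $\eta\le\varepsilon\lambda/2$. For $x\in B$ define
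$$m_x(t)=Q_t1_{B(x,\rho)}(x),\qquad\theta(x)=\inf\{t>0:m_x(t)\le\varepsilon\}.$$
Thus $\theta(x)$ is a time scale for leaving $B(x,\rho)$. It may be infinite, and by \eqref{dini} it is bounded below on $B$ by a positive number. Since $m_x$ is continuous, \eqref{Qprop} gives
\begin{equation}\label{m}
m_x(t)\ge\varepsilon\min\{1,\theta(x)/t\},\qquad\P_x\big(Y_{\theta(x)^\sigma}\in B(x,\rho)\big)\le C_\sigma\varepsilon\ \hbox{ if }\theta(x)<\infty.
\end{equation}

\emph{Step 1: every point has a faster neighbor.} Let $x\in\frac12B$, $\tau=\tau_{B(x,2\rho)}$ and $\xi=X_\tau$. Then $B(\xi,\rho)\subset B\setminus\overline B(x,\rho/2)$. By Lemma \ref{lem:mvf} and \eqref{eta},
$$\E_xm_\xi(\tau)=\P_x\big(Y_{\ell(\tau)}\in B(\xi,\rho)\big)\le\eta.$$
If $\theta(\xi)\ge\lambda\tau$ then $m_\xi(\tau)\ge\varepsilon\lambda$, by \eqref{m}. Therefore
\begin{equation}\label{acc}
\P_x\big(\theta(\xi)\ge\lambda\tau\big)\le1/2.
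\end{equation}
Suppose that $t=\theta(x)<\infty$. If $S_{t^\sigma}<\tau$, then $Y$ stays in $B(x,2\rho)$ up to time $t^\sigma$. So either $Y_{t^\sigma}\in B(x,\rho)$ or the event estimated in \eqref{eta} occurs. By the independence of $S$ and $X$,
$$\tfrac12\P_x(\tau>s_0t)\le\P_x(S_{t^\sigma}<\tau)\le C_\sigma\varepsilon+\eta\le\tfrac18.$$
With probability at least $1/4$ we thus have $\theta(\xi)<\lambda\tau\le\theta(x)/2$. In particular there is a point $x'$ with $d(x,x')=2\rho$ and $\theta(x')\le\theta(x)/2$.

\emph{Step 2: a very fast point.} Let $\theta_*=\inf_{\frac14B}\theta>0$. It is finite by \eqref{acc} with $x=x_0$. Start at a point of $\frac14B$ where $\theta\le2\theta_*$ and apply Step 1 $k$ times. The total displacement is at most $2k\rho=r/20$. We reach a point $y$ with
$$\theta(y)\le2^{1-k}\theta_*<\theta_*,\quad\hbox{and hence}\quad r/4\le d(y,x_0)<3r/10.$$

\emph{Step 3: the center is reached slowly.} If $x\in\frac15B$ then $\xi\in\frac14B$, so $\theta(\xi)\ge\theta_*$, and \eqref{acc} gives $\P_x(\tau_{B(x,2\rho)}\le\theta_*)\le1/2$. A continuous path from $y$ to $\frac1{10}B$ first meets the sphere $d(\cdot,x_0)=3r/20$. After that it completes at least $k$ successive displacements of size $2\rho$, and the first $k$ of them begin in $\frac15B$. By the strong Markov property,
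\begin{equation}\label{slow}
\P_y\big(X\hbox{ enters }\tfrac1{10}B\hbox{ by time }\theta_*\big)\le2^{-k}.
\end{equation}

\emph{Step 4: proof of \eqref{claim}.} Let $B'=\frac1{20}B$, $u=h_{B',B}$, $t=\theta(y)$ and $\varsigma=\min\{\htau_{B(y,\rho)},t^\sigma\}$. Then $u(y)=\E_yu(Y_\varsigma)$. Since $u=0$ outside $B$, there are three cases to consider.
\begin{itemize}
\item $Y_\varsigma\in B(y,\rho)$. Then $\varsigma=t^\sigma$, so by \eqref{m} this has probability at most $C_\sigma\varepsilon$. Here $u(Y_\varsigma)\le C_Hu(y)$, and the contribution is at most $u(y)/16$.
\item $Y_\varsigma\in\frac1{10}B$. Then $X$ has entered $\frac1{10}B$ by time $S_{t^\sigma}$. By \eqref{slow} this has probability at most $2^{-k}+\P(tS_1>\theta_*)\le C2^{-\sigma k}$.
\item $Y_\varsigma$ lies elsewhere in $B$. By \eqref{eta} this has probability at most $\eta$, and by \eqref{hA} we have $u(Y_\varsigma)\le C\kappa$.
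\end{itemize}
Hence $u(y)\le C(2^{-\sigma k}+\kappa^{3/2})$. Let $z'$ be the point at distance $3r/20$ from $x_0$ on a geodesic from $x_0$ to $y$. Boundedly many applications of \eqref{H} along this geodesic give $u(z')\le Cu(y)$. Therefore
$$\kappa(B')\le h_{B',5B'}(z')\le u(z')\le C(2^{-\sigma k}+\kappa^{3/2})\le\kappa/2,$$
if $\kappa_0$ is small enough.

\emph{Step 5: conclusion.} Suppose that $\kappa(B)\le\kappa_0$, and let $B_j=20^{-j}B$. By \eqref{claim}, $\kappa(B_j)\le2^{-j}$. Start $Y$ at $x_0$, and let $A_j$ be the event that $Y$ enters $B_j\setminus\overline B_{j+2}$ before leaving $5B_j$. By \eqref{hA}, $\P_{x_0}(A_j)\le C2^{-j}$, so almost surely only finitely many $A_j$ occur. On the other hand, $R_t=\sup_{u\le t}d(x_0,Y_u)$ is positive for all $t>0$ because $\mu$ has no atoms, and $R_t\to0$ as $t\to0$ by right continuity. The event $A_j$ occurs as soon as $20^{-j-2}r<R_t<20^{-j}r$ for some $t$. So infinitely many $A_j$ occur, a contradiction.
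\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The doubling property}\label{sec:doubling}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we assume (a). For bounded open $\Omega$ let
$$\phi_\Omega(x)=\E_x\big[\tau_\Omega^{\sigma-1}\big].$$
This is a multiple of $L_\Omega^{1-\sigma}1$. For the Laplacian it is the large harmonic function studied in \cite{AD}.

\begin{lem}\label{lem:phi}
The function $\phi_\Omega$ is a finite solution of $L^\sigma_\Omega\phi_\Omega=0$ in $\Omega$. If $4B\subset\Omega$, then $\phi_\Omega\le CT(B)^{\sigma-1}$ on $2B$.
\end{lem}

\begin{proof}
Let $x\in U\Subset\Omega$. Condition on $X$, and put $b=\tau_\Omega$ and $\chi(s)=(b-s)^{\sigma-1}1_{\{s<b\}}$. There is $b'\in(0,b)$ such that $X_s\notin U$ for $b'\le s\le b$, so $\htau_U\le\ell(b')$. The Beta integral
$$\frac{\sin\pi\sigma}\pi\int_0^c(c-v)^{\sigma-1}\frac{t^\sigma\,dv}{v^\sigma(t+v)}=(t+c)^{\sigma-1},\qquad t=b'-s,\quad c=b-b',$$
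says that $\E\chi(s+S_{\ell(b'-s)})=\chi(s)$ for $s<b'$. By the strong Markov property of $S$ we get $\E_x[\chi(S_{\htau_U})\mid X]=b^{\sigma-1}$. Taking expectations and using the strong Markov property of $X$ gives $\E_x\phi_\Omega(Y_{\htau_U})=\phi_\Omega(x)$.

For a cutoff function $\psi$ supported in $\Omega$ we have
$$\int\psi^2\,\P_x(\tau_\Omega\le t)\,d\mu\le\langle\psi,\psi-e^{-tL_\Omega}\psi\rangle\le t\cE(\psi,\psi).$$
So $\phi_\Omega$ is locally integrable, and by \eqref{H} it is finite in $\Omega$.

Let $T=T(B)$ and $\varepsilon=1/(4C_H)$, and choose $x\in B$ with $\E_x\tau_B\ge(1-\varepsilon)T$. Since $\E_x\tau_B\le\varepsilon T+T\,\P_x(\tau_B>\varepsilon T)$, we have $\P_x(\tau_B\le\varepsilon T)\le2\varepsilon$. As $t^{\sigma-1}$ is decreasing,
$$\phi_\Omega(x)\le(\varepsilon T)^{\sigma-1}+\E_x\big[\phi_\Omega(X_{\tau_B});\tau_B\le\varepsilon T\big]\le(\varepsilon T)^{\sigma-1}+2\varepsilon C_H\phi_\Omega(x).$$
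Absorb the last term and apply \eqref{H} on $2B$.
\end{proof}

\begin{proof}[Proof of {\upshape(a)}$\Rightarrow${\upshape(b)}]
We first show that $T(2B)\le CT(B)$. Let $B_i=B(x_i,r_i)$, $i=1,2$, with $r\le r_i\le2r$ and $d(x_1,x_2)=10r$. Put $\Omega=B(x_1,20r)\setminus\frac15\overline B_2$, so that $4B_1\subset\Omega$. Let $y$ lie on a geodesic from $x_2$ to $x_1$, with $d(y,x_2)=3r_2/5$. By Theorem \ref{thm:hit} for $L^\sigma_{B_2}$, the diffusion started at $y$ enters $\frac15B_2$ before leaving $B_2$ with probability at least $\kappa_0$. Hence $\P_y(\tau_\Omega\le2T(B_2)/\kappa_0)\ge\kappa_0/2$. By \eqref{H} along the geodesic from $y$ to $x_1$ and by Lemma \ref{lem:phi},
$$cT(B_2)^{\sigma-1}\le\phi_\Omega(y)\le C\phi_\Omega(x_1)\le CT(B_1)^{\sigma-1}.$$
Thus $T(B_1)\le CT(B_2)$. Using this twice, with $d(x,x')=10r$, we get $T(B(x,2r))\le CT(B(x',r))\le CT(B(x,r))$.

Now fix $B=B(x_0,r)$, take $\Omega=5B$, and let $z$ and $G$ be as in Lemma \ref{lem:green}. In this case
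$$Gf(x)=\frac1{\Gamma(\sigma)}\E_x\int_0^{\tau_{5B}}f(X_t)\,t^{\sigma-1}\,dt,$$
so $G1_B(z)\le CT(5B)^\sigma$. For $y\in\frac14B$, Jensen's inequality and Lemma \ref{lem:phi} give
$$G1_{\frac12B}(y)\ge c\,\E_y\big[\tau_{\frac12B}^\sigma\big]\ge c\,\phi_{\frac12B}(y)^{-\sigma/(1-\sigma)}\ge cT(\tfrac18B)^\sigma\ge cT(5B)^\sigma.$$
By three applications of Theorem \ref{thm:hit}, the process $Y$ started at $z$ enters $\frac19B$ with probability at least $\kappa_0^3$. Therefore $G1_{\frac12B}(z)\ge cT(5B)^\sigma\ge cG1_B(z)$. Since $G(z,\cdot)\asymp g$ on $B$, it follows that $0<g<\infty$ and $\mu(\frac12B)\ge c\mu(B)$. The rest of (b) is the case $\Omega=M$ of (a).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From the fractional to the parabolic Harnack inequality}\label{sec:nec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In Subsections \ref{sub:Y} and \ref{sub:X} we assume (b) and take $\Omega=M$. Constants depend on $\sigma$, $C_H$ and the doubling constant. On an unbounded geodesic space doubling implies reverse doubling:
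\begin{equation}\label{rvd}
\sup_B\mu(B)/\mu(KB)\to0\quad\hbox{as }K\to\infty.
\end{equation}

\subsection{Exit times of the jump process}\label{sub:Y}

\begin{lem}\label{lem:jump}
The diffusion has infinite lifetime. There is $\alpha>0$ such that $\P_x(Y_{\htau_B}\notin KB)\le CK^{-\alpha}$ for all balls $B$, all $x\in B$ and all $K\ge1$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:hit}, for each $R$ the process $Y$ started at $x$ visits $M\setminus B(x,R)$ with probability at least $\kappa_0$. So its range in $M$ is unbounded with probability at least $\kappa_0$. If the lifetime $\zeta$ of $X$ is finite, then $S$ jumps over $\zeta$ and this range is bounded. Hence $\P_x(\zeta=\infty)\ge\kappa_0$ for all $x$. Applying L\'evy's zero-one law along the times $\tau_{B(x,n)}$, we get $\zeta=\infty$ almost surely.

Fix $x$, $r$ and $n$. For $0\le j\le n$ let $B_j=B(x,8^jr)$ and $u_j(y)=\P_y(Y_{\htau_{B_j}}\notin B_n)$, which is a solution in $B_j$. Put $R=8^jr$ and $B'=B(x',R/2)$, where $d(x,x')=3R/2$. Then $B'\cap B_j=\emptyset$, $x\in3\overline{B'}$ and $5B'\subset\frac12B_{j+1}$. So Theorem \ref{thm:hit} gives $\P_x(Y_{\htau_{B_j}}\in\frac12B_{j+1})\ge\kappa_0$. By the strong Markov property and \eqref{H},
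$$u_{j+1}(x)\ge u_j(x)+\kappa_0C_H^{-1}u_{j+1}(x),\qquad j<n.$$
Thus $u_0(x)\le(1-\kappa_0/C_H)^n$, which is the claim when $x$ is the center of $B$. For any other $x$ in a ball $B$ of radius $r$, and $K\ge3$, the event $Y_{\htau_B}\notin KB$ implies $Y_{\htau_{B(x,2r)}}\notin B(x,(K-1)r)$.
\end{proof}

\begin{lem}[Absence of traps]\label{lem:trap}
For all balls $B$ and all $K\ge1$ we have $\hT(B)\le CK^{-\alpha}\hT(KB)$.
\end{lem}

\begin{proof}
The rate at which $Y$ jumps from $y$ into a set $A$ is
$$J(y,A)=\frac\sigma{\Gamma(1-\sigma)}\int_0^\infty\P_y(X_s\in A)\,\frac{ds}{s^{1+\sigma}}.$$
By \eqref{rvd} there is $K_0\ge2$ such that $\mu(B)\le\mu(\frac12K_0B)/(4C_H)$ for all $B$. We claim that
\begin{equation}\label{Jlow}
J(y,M\setminus B)\ge c/\hT(K_0B),\qquad y\in B.
\end{equation}
Let $U=K_0B$, and let $\mathbf e$ be an independent exponential time with rate $\lambda=1/(8C_H\hT(U))$. Put $w(y)=\P_y(Y_{\mathbf e}\in B)$. By symmetry $\int w\,d\mu\le\mu(B)$, so $\inf_{\frac12U}w\le1/(4C_H)$. The function $f(y)=\E_yw(Y_{\htau_U})$ is a solution in $U$, and $|f(y)-w(y)|\le\P_y(\mathbf e\le\htau_U)\le\lambda\hT(U)$. By \eqref{H}, for $y\in B$,
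$$w(y)\le C_H\inf_{\frac12U}w+2C_H\lambda\hT(U)\le\tfrac12.$$
The density of $S_t$ is at most $Cts^{-1-\sigma}$, so that of $S_{\mathbf e}$ is at most $C\lambda^{-1}s^{-1-\sigma}$. Hence $\frac12\le\P_y(X_{S_{\mathbf e}}\in M\setminus B)\le C\lambda^{-1}J(y,M\setminus B)$, and \eqref{Jlow} follows.

Let $x\in B$ and $K\ge2$. Lemma \ref{lem:jump}, the compensation formula for the jumps of $S$, and \eqref{Jlow} for the ball $KB$ give
$$CK^{-\alpha}\ge\P_x(Y_{\htau_B}\notin KB)=\E_x\int_0^{\htau_B}J(Y_t,M\setminus KB)\,dt\ge\frac{c\,\E_x\htau_B}{\hT(K_0KB)}.$$
This proves the lemma for $K\ge2K_0$. For smaller $K$ it is trivial.
\end{proof}

\begin{lem}\label{lem:scale}
The function $\Psi(x,r)=\hT(B(x,r))^{1/\sigma}$ is a scale function, and $\E_x\htau_{B(x,r)}\ge c\Psi(x,r)^\sigma$.
\end{lem}

\begin{proof}
Let $B=B(x_0,r)$, $z$, $G$ and $g$ be as in Lemma \ref{lem:green}. We show that
\begin{equation}\label{two}
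c\,\hT(\tfrac12B)\le g\mu(B)\le C\hT(\tfrac14B).
\end{equation}

Let $r/2\le s<s'\le r$, $U=B(x_0,s)$, $x\in U$ and $\rho=c'(s'-s)$. By Lemma \ref{lem:trap} we can fix $c'$ so small that $\hT(B(x,2\rho))\le\frac12\hT(B(x,s'-s))\le\frac12\hT(B(x_0,s'))$. Split $\htau_U$ into the time spent inside and outside $B(x,\rho)$. The strong Markov property and \eqref{green} give
\begin{align*}
\E_x\htau_U&\le\hT(B(x,2\rho))+\sup_{y\in U\setminus B(x,2\rho)}G1_{U\cap B(x,\rho)}(y)+G1_{U\setminus B(x,\rho)}(x)\\
&\le\tfrac12\hT(B(x_0,s'))+C\Big(\frac r{s'-s}\Big)^pg\mu(B).
\end{align*}
The first inequality in \eqref{two} now follows from \eqref{iter}.

For the second, let $A=\int_0^{\htau_{5B}}1_{\frac18B}(Y_t)\,dt$ and $x\in5B$. On a geodesic of length $12r$ issuing from $x$ place balls $B_0,\dots,B_n$, $n=600$, of radius $r/100$, with $B_0$ centered at $x$ and consecutive centers $r/50$ apart. Then $\overline B_{i-1}\subset3\overline B_i$ and $B_n\cap5B=\emptyset$. Run $Y$ in stages. Stage $i$ begins in $\overline B_{i-1}$. It ends in success when $Y$ enters $B_i$, and in failure if $Y$ first leaves $5B_i$. By Theorem \ref{thm:hit}, the event $F$ that all stages succeed has probability at least $\kappa_0^n$.

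Stage $i$ contributes to $A$ only if $5B_i$ meets $\frac18B$. In that case $5B_i\subset\frac14B$, so the stage has mean duration at most $\hT(\frac14B)$. Hence $\E_x[A;F]\le n\hT(\frac14B)$, and
$$\P_x(A<b)\ge\kappa_0^n/2,\qquad b=2n\kappa_0^{-n}\hT(\tfrac14B).$$
This holds for all $x\in5B$, so the strong Markov property gives $\P_x(A>jb)\le(1-\kappa_0^n/2)^j$. Therefore $cg\mu(\frac18B)\le G1_{\frac18B}(z)=\E_zA\le C\hT(\frac14B)$, and doubling completes the proof of \eqref{two}.

By \eqref{two}, $\hT(2B)\le C\hT(B)$ for all balls. Together with Lemma \ref{lem:trap} and the monotonicity of $\hT$, this shows that $\Psi$ is a scale function. Finally $B\setminus\frac12B$ contains a ball of radius $r/4$, so \eqref{green}, doubling and \eqref{two} give $\E_{x_0}\htau_{5B}\ge G1_{B\setminus\frac12B}(x_0)\ge cg\mu(B)\ge c\hT(5B)$.
\end{proof}

\subsection{Transference to the diffusion}\label{sub:X}

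The next lemma controls the excursions that $X$ makes during the jumps of $S$, which $Y$ does not see.

\begin{lem}\label{lem:X}
We have $\E_x\tau_{B(x,r)}\asymp\Psi(x,r)$. Moreover,
$$\epsilon(K):=\sup_B\sup_{y\in B}\P_y\big(\tau_{KB}\le S_{\htau_B}\big)\to0\quad\hbox{as }K\to\infty.$$
\end{lem}

\begin{proof}
Let $B=B(x,r)$ and $\Psi=\Psi(x,r)$. For $y\in B$ and $\Lambda\ge1$,
\begin{equation}\label{upper}
\P_y(S_{\htau_B}>\Lambda\Psi)\le\P_y(\htau_B>\Lambda^{\sigma/2}\Psi^\sigma)+\P(S_1>\Lambda^{1/2})\le C\Lambda^{-\sigma/2}.
\end{equation}
Since $\tau_B\le S_{\htau_B}$, the Markov property gives $T(B)\le C\Psi$.

From $\E_x\htau_B\le t+\Psi^\sigma\P_x(\htau_B>t)$ and Lemma \ref{lem:scale} we find $c_0>0$ such that, for all balls,
\begin{equation}\label{surv}
\P_x(\htau_B>c_0\Psi^\sigma)\ge c_0.
\end{equation}
We improve this to
\begin{equation}\label{omega}
\omega(s):=\sup_{x,r}\P_x(\htau_B\le s\Psi^\sigma)\to0\quad\hbox{as }s\to0.
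\end{equation}
Fix $n$ and $K$, put $\rho=r/(nK)$, and let $Y$ make $n$ successive exits from balls of radius $\rho$, each centered at the current position. By Lemma \ref{lem:jump}, outside an event of probability $CnK^{-\alpha}$ each displacement is less than $K\rho$, and then $Y$ stays in $B$ throughout. By \eqref{surv}, each exit that starts in $B$ takes longer than $c_{n,K}\Psi^\sigma$ with conditional probability at least $c_0$. So $\omega(c_{n,K})\le CnK^{-\alpha}+(1-c_0)^n$. Choosing first $n$ and then $K$ large proves \eqref{omega}.

Now let $\tau=\tau_{2B}$ and $\xi=X_\tau$, so that $B(\xi,r)\cap B=\emptyset$. If $s$ is small, \eqref{Qprop} and \eqref{surv} give $Q_t1_{B(\xi,r)}(\xi)\ge c_0/C_\sigma$ for all $t\le s\Psi$. By Lemma \ref{lem:mvf} and scaling,
\begin{align*}
\frac{c_0}{C_\sigma}\P_x(\tau\le s\Psi)&\le\P_x\big(\tau\le s\Psi,\ Y_{\ell(\tau)}\notin B\big)\le\P_x\big(\htau_B\le\ell(s\Psi)\big)\\
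&\le\omega(s^{\sigma/2})+\P\big(\ell(1)>s^{-\sigma/2}\big).
\end{align*}
Hence
\begin{equation}\label{survX}
\sup_{x,r}\P_x\big(\tau_{B(x,r)}\le s\Psi(x,r)\big)\to0\quad\hbox{as }s\to0.
\end{equation}
In particular $\E_x\tau_B\ge c\Psi$. Finally, for $y\in B$, \eqref{upper} gives
$$\P_y(\tau_{KB}\le S_{\htau_B})\le C\Lambda^{-\sigma/2}+\P_y\big(\tau_{B(y,(K-1)r)}\le\Lambda\Psi\big).$$
For fixed $\Lambda$ the last term tends to $0$ uniformly as $K\to\infty$, by \eqref{survX} and because $\Psi$ is a scale function.
\end{proof}

\begin{proof}[Proof of {\upshape(b)}$\Rightarrow${\upshape(c)}]
By Lemmas \ref{lem:scale} and \ref{lem:X}, only Harnack's inequality for $L$ remains. Fix $K\ge2$ with $\epsilon(K)\le\min\{\kappa_0/2,1/(4C_H)\}$. Let $h\ge0$ be a bounded solution of $Lh=0$ in $B(x_0,20Kr)$, and let $x\in B(x_0,2r)$.

Let $B=B(x,\rho)$ with $\rho\le r$. Given $S$, the time $S_{\htau_B}$ is a stopping time of $X$, so $h(y)=\E_yh\big(X_{\min\{S_{\htau_B},\tau_{KB}\}}\big)$ for $y\in B$. Hence, on $B$, the function $h$ differs by at most $\epsilon(K)\sup_{K\overline B}h$ from $f(y)=\E_y(h1_{KB})(Y_{\htau_B})$. Since $f\ge0$ and $L^\sigma f=0$ in $B$, \eqref{H} gives
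\begin{equation}\label{almost}
h(x)\le C_H\inf_{B(x,\rho/2)}h+\tfrac12\sup_{\overline B(x,K\rho)}h.
\end{equation}

Next let $B=B(x,\rho)$ with $\rho\le3r$. By Theorem \ref{thm:hit} and the choice of $K$, the diffusion started in $3\overline B$ hits $\overline B$ before leaving $5KB$ with probability at least $\kappa_0/2$. So $\inf_{3\overline B}h\ge\frac{\kappa_0}2\inf_{\overline B}h$. Iterating, we find $q$ such that
$$\inf_{B(x,\rho/2)}h\le C(r/\rho)^q\inf_{B(x_0,r)}h,\qquad\rho\le r.$$
Insert this in \eqref{almost} with $\rho=(s'-s)/K$, where $r\le s<s'\le2r$. We obtain
$$\sup_{B(x_0,s)}h\le\tfrac12\sup_{B(x_0,s')}h+C\Big(\frac r{s'-s}\Big)^q\inf_{B(x_0,r)}h.$$
By \eqref{iter}, $\sup_{B(x_0,r)}h\le C\inf_{B(x_0,r)}h$. Chaining along geodesics replaces $20K$ by $2$.
\end{proof}

\subsection{The parabolic inequality}\label{sub:phi}

We use the following combination of \cite[Theorem~7.4]{GT} and \cite[Theorem~3.1]{BGK}, in which the metric need not be geodesic.

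\medskip
\noindent\textbf{Theorem of Grigor'yan--Telcs and Barlow--Grigor'yan--Kumagai.} \textit{Consider a strongly local regular Dirichlet form on an unbounded metric space with precompact balls and a doubling measure. Suppose that, for some $C$ and $\delta\in(0,1)$, nonnegative harmonic functions in any ball $B$ satisfy $\sup_{\delta B}h\le C\inf_{\delta B}h$, and that $\E_x\tau_{B(x,s)}\asymp s^\beta$ for some $\beta>1$. Then the parabolic Harnack inequality holds with scale $s^\beta$.}

\begin{proof}[Proof of {\upshape(c)}$\Rightarrow${\upshape(d)}]
We change the metric as in \cite[Section~5]{BM}. Let $\Psi(x,r)=\E_x\tau_{B(x,r)}$. Since $\Psi$ is a scale function, $\Psi(x,d(x,y))+\Psi(y,d(x,y))$ is a quasimetric. By \cite[Proposition~14.5]{Heinonen} it is comparable to $\tilde d(x,y)^\beta$ for some metric $\tilde d$ and some $\beta\ge2$. If $s^\beta\asymp\Psi(x,r)$, the balls of $\tilde d$ satisfy
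$$B(x,r/C)\subset\tilde B(x,s)\subset B(x,Cr),$$
and every $s>0$ arises in this way. So $(M,\tilde d,\mu)$ satisfies the hypotheses of the theorem above. Given $B(x,r)$, take $s^\beta=c\Psi(x,r)$, with a fixed $c$ so small that $\tilde B(x,s)\subset B(x,r)$. The parabolic Harnack inequality for $\tilde B(x,s)$ gives \eqref{PHI} for $B(x,r)$, with a smaller $\delta$. This completes the proof of Theorem A.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples and applications}\label{sec:ex}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Time changes of the Laplacian: proof of Theorem B(i)}

Let $n\ge3$, $0\le\gamma<n$, $w=(1+|x|^2)^{-\gamma/2}$ and $L=-w^{-1}\Delta$ on $L^2(\R^n,w\,dx)$, with the Euclidean distance. The measure is doubling, and the solutions of $Lh=0$ are the harmonic functions. The mean exit time from a ball is the classical Green potential of $w$ in that ball. If $\gamma<2$, then $\E_x\tau_{B(x,r)}\asymp r^2(1+|x|+r)^{-\gamma}$, which is a scale function. If $\gamma\ge2$, then $\E_0\tau_{B(0,r)}=O(\log r)$ as $r\to\infty$, so (c) fails. By Theorem A, for each $\sigma\in(0,1)$ the operator $L^\sigma$ satisfies Harnack's inequality if and only if $\gamma<2$. Theorem B(i) is the case $n=3$, $\gamma=2$.\qed

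\subsection{A line with two different ends: proof of Theorem B(ii)}

Let $\gamma=2\sigma-1\in(0,1)$. Put $w(x)=1$ for $x\ge0$ and $w(x)=(1+|x|)^{-1/2}$ for $x<0$. On $M=\R$ take
$$d\mu=w\,dx,\qquad Lf=-w^{-1}(wf')',\qquad d(x,y)=|s(x)-s(y)|,\quad s(x)=\int_0^xw^{-1/\gamma}.$$
The function $H(x)=\int_0^xw^{-1}$ solves $LH=0$. It equals $s$ for $x>0$. It is $o(|s|)$ as $x\to-\infty$, because there $|H|\asymp|x|^{3/2}$ and $|s|\asymp|x|^{1+1/(2\gamma)}$. So $H-\inf_{B(0,2R)}H$ is $o(R)$ at the origin and at least $R/2$ at $x=R/2$. Hence $L$ does not satisfy Harnack's inequality.

Let $\cE_\sigma(f)=\|L^{\sigma/2}f\|_2^2$. Call an interval $I$ \emph{regular} if $1+|s|$ varies on it by a factor of at most $4$. On such an interval $w$ is comparable to a constant $w_I$, and $w_I|I|^{-\gamma}\asymp l(I)^{-\gamma}$, where $l(I)$ is the $d$-length of $I$. By the spectral theorem,
$$\cE_\sigma(f)=c\int_0^\infty\inf_v\big\{\|f-v\|_2^2+t\cE(v,v)\big\}\,\frac{dt}{t^{1+\sigma}}.$$
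Restrict both terms in the infimum to a regular interval $I$, and use the same formula for the Neumann Laplacian $\Delta_I$ of $I$. Expanding in cosines and using $\sigma>1/2$, we get
$$\cE_\sigma(f)\ge cw_I\|(-\Delta_I)^{\sigma/2}f\|^2_{L^2(I,dx)}\ge c\,l(I)^{-\gamma}\big(\operatorname{osc}_If\big)^2.$$
Cutting an arbitrary interval at the points $s=\pm2^j$, $j\ge0$, and summing a geometric series gives
\begin{equation}\label{morrey}
|f(x)-f(y)|^2\le Cd(x,y)^\gamma\cE_\sigma(f).
\end{equation}

We claim that each ball $B=B(x,r)$ supports a function $\varphi$ with $\varphi(x)=1$ and $\cE_\sigma(\varphi)\le Cr^{-\gamma}$. A function $\varphi$ that is supported in a regular interval $I$ and is $C/l(I)$-Lipschitz for $d$ satisfies
$$\cE_\sigma(\varphi)\le\|\varphi\|_2^{2-2\sigma}\cE(\varphi,\varphi)^\sigma\le Cl(I)^{-\gamma}.$$
This proves the claim if $r\le8(1+|s(x)|)$, for then $\frac1{16}B$ is regular. Otherwise choose $k$ with $r/8\le2^k<r/4$. Let $\varphi_j$ equal $1$ for $|s|\le2^j$, vanish for $|s|\ge2^{j+1}$, and be linear in $s$ in between. Each $\varphi_{j+1}-\varphi_j$ is a sum of two functions of the above kind, so $\cE_\sigma(\varphi_n-\varphi_k)\le C2^{-k\gamma}$ for all $n>k$. The diffusion is recurrent, so $\cE_\sigma(f)$ is the integral of $(f(x)-f(y))^2$ against a positive kernel, with no killing term. As $\varphi_n\to1$, Fatou's lemma gives $\cE_\sigma(\varphi_k)\le Cr^{-\gamma}$, and we take $\varphi=\varphi_k$.

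By \eqref{morrey} points have positive capacity. The function $h(y)=\P_y(Y\hbox{ hits }x\hbox{ before }\htau_B)$ minimizes $\cE_\sigma$ among functions that equal $1$ at $x$ and vanish outside $B$, see \cite[Chapter~4]{FOT}. By the claim and \eqref{morrey}, $h\ge1/2$ on $\delta B$ for a fixed $\delta>0$. If $f\ge0$ solves $L^\sigma f=0$ in $2B$, then $f(y)\ge h(y)f(x)\ge f(x)/2$ for $y\in\delta B$. Chaining gives \eqref{H} for $L^\sigma$.\qed

\subsection{Stability}

\begin{cor}
Let $L$ and $L'$ satisfy the general assumption on the same metric space, with comparable Dirichlet forms and comparable doubling measures. If $L^\sigma$ satisfies Harnack's inequality for one $\sigma\in(0,1)$, then $(L')^{\sigma'}$ satisfies it for all $\sigma'\in(0,1]$.
\end{cor}

\begin{proof}
By Subsection \ref{sub:phi}, $L$ satisfies the parabolic Harnack inequality with scale $s^\beta$ in the metric $\tilde d$. This property is equivalent to doubling together with Poincar\'e and cutoff Sobolev inequalities, and so it passes to comparable forms and measures, see \cite{GHL} and \cite[Section~4]{KM}. Hence $L'$ satisfies (d), and therefore (e).
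\end{proof}

\subsection{Gaussian bounds from the kernel of one power}

\begin{cor}
Let $\mu$ be doubling and $e^{-tL}1=1$. Suppose that, for one $\sigma\in(0,1)$,
$$\int_0^\infty p^M_t(x,y)\,\frac{dt}{t^{1+\sigma}}\asymp\frac1{\mu(B(x,d(x,y)))\,d(x,y)^{2\sigma}},\qquad x\ne y.$$
Then $p^M_t$ satisfies two-sided Gaussian bounds.
\end{cor}

\begin{proof}
The left side is a multiple of the jump kernel of $L^\sigma$. Under doubling and reverse doubling, a pure jump form with such a kernel of order $2\sigma<2$ satisfies Harnack's inequality and $\hT(B(x,r))\asymp r^{2\sigma}$, see \cite{CKW2,CKW3}. So (b) holds. By Theorem A and Lemma \ref{lem:X}, (c) holds with $\E_x\tau_{B(x,r)}\asymp r^2$. On a geodesic space this is equivalent to two-sided Gaussian bounds \cite[(1.12)]{GT}.
\end{proof}

\subsection{Covering manifolds}

In the presence of symmetry the doubling hypothesis in (b) can be removed.

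\begin{cor}
Let $M$ be a noncompact regular cover of a closed Riemannian manifold, and let $0<\sigma<1$. Then $(-\Delta)^\sigma$ satisfies Harnack's inequality on $M$ if and only if the deck group has polynomial growth.
\end{cor}

\begin{proof}
Polynomial growth implies (d) with $\Psi=r^2$, see \cite[Section~5.6]{SC}. Conversely, assume \eqref{H} on $M$. Balls of equal radius have comparable volume, so \eqref{rvd} holds. No other property of $\mu$ was used in Lemmas \ref{lem:jump} and \ref{lem:trap} or in the first inequality of \eqref{two}.

If the radius $r$ of $B$ is large, a deck transformation maps any given ball of radius $r/20$ into $\frac14B$. So every stage in the proof of Lemma \ref{lem:scale} has mean duration at most $\hT(\frac14B)$, and the same argument with $A=\htau_{5B}$ gives $\hT(5B)\le C\hT(\frac14B)$. Since $G_{5B}\le G_{10B}$, \eqref{green} gives $g(B)\le Cg(2B)$. Therefore
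$$g(2B)\mu(2B)\le C\hT(10B)\le C\hT(\tfrac12B)\le Cg(B)\mu(B)\le Cg(2B)\mu(B).$$
In particular $0<g(2B)<\infty$, and $\mu(2B)\le C\mu(B)$ for all large balls. Hence $M$ and its deck group have polynomial growth.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
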